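# Sumsets of Dense Sets Contain Affine Subspaces of Almost Full Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sanders proved that if $A\subseteq\mathbb F_2^n$ has density $\alpha$, then $A+A$ contains a subspace of dimension $\Omega(\alpha n)$. Answering a question of Green to first order, we show that the sum of any two sets of fixed positive density contains an affine subspace of dimension $(1-o(1))n$. Moreover, such affine subspaces cover almost all popular sums. Along the way we show that a measure on the Cantor group is $L^p$-improving if and only if it has power decay on cosets of open subgroups.

## 1. Introduction

### 1.1. The sumset phenomenon

Jin [Jin02] discovered that the sum of two sets of integers of positive upper Banach density is piecewise syndetic. Bergelson, Furstenberg and Weiss [BFW06] showed that it is even piecewise Bohr, and Beiglböck, Bergelson and Fish [BBF10] proved this in every countable amenable group. Thus such a sumset contains arbitrarily long progressions if the group is $\mathbb Z$, and cosets of arbitrarily large finite subgroups if the group is $\bigoplus_{\mathbb N}\mathbb F_2$.

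These theorems leave open how large the structured pieces are, compared with the window in which the summands are dense. For dense subsets of $\{1,\dots,N\}$ the question goes back to Bourgain [Bou90]. Green [Gre02] found progressions of length $\exp(c\sqrt{\log N})$ in the sumset, and Ruzsa [Ruz91] showed that length $\exp((\log N)^{2/3+\varepsilon})$ cannot be guaranteed.

### 1.2. Flats in sumsets

By a *flat* we mean a coset of a subspace. Green [Gre05, Problem 9.2] asked for the largest dimension of a flat which must occur in $A+A$ when $A\subseteq\mathbb F_2^n$ has density $\alpha$. He obtained the lower bound $\Omega(\alpha^2n)$. The best known bounds are as follows; see also [CS10], and [JK26] for a recent account.

**Theorem 1** ([San11], [Gre05]). *If $A\subseteq\mathbb F_2^n$ has density $\alpha$, then $A+A$ contains a subspace of dimension $\Omega(\alpha n)$. For fixed $\alpha<1/2$ there is a set $A$ of density at least $\alpha$ such that every flat in $A+A$ has codimension $\Omega_\alpha(\sqrt n)$.*

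Codimension $o(n)$ was known only for densities at least $1/2-o(1)$ [San11]. Much better bounds are available if one allows more summands, or asks only for most of a flat [San12, Fei26, HKL26]. Our main result concerns two summands and entire flats.

**Theorem 2.** *Let $\alpha,\varepsilon>0$ and let $n$ be sufficiently large. If $A,B\subseteq\mathbb F_2^n$ have density at least $\alpha$, then $A+B$ contains a flat of dimension at least $(1-\varepsilon)n$.*

In fact these flats are present almost everywhere. Put $1_A*1_B(w)=2^{-n}|A\cap(B+w)|$.

**Theorem 3.** *Let $\varepsilon>0$, let $n\ge n_0(\varepsilon)$ and let $A,B\subseteq\mathbb F_2^n$. With at most $\varepsilon2^n$ exceptions, every $w$ with $1_A*1_B(w)\ge\varepsilon$ belongs to a flat of codimension at most $\varepsilon n$ which is contained in $A+B$.*

Theorem 2 follows, because $1_A*1_B\ge\alpha^2/2$ on a set of density at least $\alpha^2/2$.

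**Remark 1.1.** The proof uses compactness and gives no explicit rate. It does not decide whether codimension $O_\alpha(\sqrt n)$ is possible. It also uses characteristic two, and we claim nothing about the integer problem.

### 1.3. Spread measures

Let $G$ be a finite vector space over $\mathbb F_2$ and let $0<\delta\le1$. Call a probability measure $\nu$ on $G$ *$\delta$-spread* if
$$\nu(C)\le 2^{-\delta\operatorname{codim}C}\qquad\text{for every flat }C\subseteq G.$$
Biased coin tossing is the basic example. We shall see that the hypercontractivity of that example [Bon70] needs no product structure.

**Theorem 4.** *For every $\delta$ there is $q>2$ such that $\|\nu*f\|_q\le\|f\|_2$ for every $G$, every $\delta$-spread $\nu$ on $G$ and every $f:G\to\mathbb R$.*

A measure on a compact abelian group is *$L^p$-improving* if convolution with it maps $L^2$ into some $L^q$ with $q>2$. Stein [Ste76] asked for a description of such measures in terms of their size. Hare [Har88] gave a description through $\Lambda(p)$ sets. For the Cantor group we obtain a geometric one.

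**Corollary 1.2.** *A probability measure $\nu$ on $\mathbb F_2^{\mathbb N}$ is $L^p$-improving if and only if there are $K,\delta>0$ such that $\nu(C)\le K\mu(C)^\delta$ for all cosets $C$ of open subgroups. Here $\mu$ is Haar measure.*

The link with sumsets is the next theorem. It says that when a spread measure misses a sumset, boundedly many characters are responsible. We write $\mu_X$ for the uniform probability measure on $X$.

**Theorem 5.** *For all $\delta,\tau>0$ there is $k$ with the following property. If $\nu$ is $\delta$-spread on $G$ and $f,g:G\to[0,1]$ satisfy $\langle\nu*f,g\rangle=0$, then $\langle\nu*f*\mu_W,g\rangle\le\tau$ for some subspace $W$ of codimension at most $k$.*

### 1.4. Organization of the paper

In Section 2 we derive Theorem 4 and Corollary 1.2 from the polynomial Freiman–Ruzsa theorem. In Section 3 we show that, in the limit, a spread measure sees only characters and Gaussian variables; this gives Theorem 5. In Section 4 we apply Theorem 5 to the flats in which the complement of $A+B$ carries a spread measure. In Section 5 we avoid all these flats simultaneously and prove Theorem 3.

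Logarithms are to base 2. Norms and inner products of functions on $G$ refer to $\mu_G$. The dual group $\hat G$ is written additively, and $\gamma(x)=\pm1$ is the value of a character. For subspaces $V\le G$ and $\Gamma\le\hat G$ put
$$\operatorname{rk}_V\Gamma=\dim\Gamma-\dim(\Gamma\cap V^\perp)=\dim V-\dim(V\cap\Gamma^\perp).$$
This quantity is increasing and subadditive in each of $V$ and $\Gamma$.

## 2. Spread measures are hypercontractive

We write $\mathbf H$ and $\mathbf I$ for entropy and mutual information. The Ruzsa distance is $d[X;Y]=\mathbf H(X'+Y')-\frac12\mathbf H(X)-\frac12\mathbf H(Y)$, where $X',Y'$ are independent copies of $X,Y$. We need the entropic forms of the polynomial Freiman–Ruzsa theorem and of the Balog–Szemerédi–Gowers lemma.

**Proposition 2.1** ([GGMT25, Theorem 1.8 and Lemma A.2]). *Let $X,Y$ be $G$-valued random variables and let $Z=X+Y$.*

1. *There is a subspace $U$ with $d[X;\mu_U]+d[Y;\mu_U]\le11\,d[X;Y]$.*
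2. $\mathbb E_z\, d[(X\mid Z=z);(Y\mid Z=z)]\le3\mathbf I(X;Y)+2\mathbf H(Z)-\mathbf H(X)-\mathbf H(Y)$.

Fix a $\delta$-spread measure $\nu$. Let $\mathrm{KL}(z)$ be the relative entropy of the law of $z$ with respect to $\nu$. The main result of this section is the following.

**Proposition 2.2.** *There is $M=M(\delta)$ such that every pair $x,z$ of $G$-valued random variables satisfies*
$$\dim G-\mathbf H(x)\le M\big(\mathbf I(x;z)+\mathbf I(x+z;z)+\mathrm{KL}(z)\big).$$

We first prove a lemma which extracts a subspace from weak additive structure. Its core is the "endgame" of [GGMT25]. Related iterations appear in [ASSV24] and [CZ25], and the notation is borrowed from polar codes [Ari09].

Let $(X_i,s_i)$, $i\le2^j$, be exchangeable random pairs, with the $X_i$ in a fixed coset of a subspace $V$. To each word $w$ of length at most $j$ in the letters $+,-$ we attach a function $(X_w,s_w)$ of the first $2^{|w|}$ pairs. The empty word gives $(X_1,s_1)$. If $(X_w',s_w')$ is the same function of the next $2^{|w|}$ pairs, put
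$$(X_{w-},s_{w-})=\big(X_w+X'_w,\ (s_w,s'_w)\big),\qquad (X_{w+},s_{w+})=\big(X_w,\ (s_w,s'_w,X_w+X'_w)\big).$$
Define the non-negative numbers
$$D_w=\dim V-\mathbf H(X_w\mid s_w),\qquad R_w=\mathbb E_s\max_{U\le V}\big(\delta\dim(V/U)-2\mathbf H(X_w\bmod U\mid s_w=s)\big).$$
Let $\tau$ bound the mutual information between any two disjoint groups of pairs, and set $\beta=\delta/200$.

**Lemma 2.3.** *There are $j$ and $c_1>0$, depending only on $\delta$, such that if $D_{+-}\le(2+\beta/2)D_-$, then $\tau+R_w\ge c_1D_-$ for some word $w$ of length at most $j$.*

*Proof.* Put $\zeta=\tau+\max_wR_w$. The chain rule gives
$$2D_w\le D_{w+}+D_{w-}\le2D_w+\tau,\qquad D_{w+}\ge D_w,\qquad D_{w-}\le D_w+\tau.\tag{1}$$
Take four copies $Y_1,\dots,Y_4$ of $X_w$, built from disjoint groups. Let $s$ consist of their four side variables together with $Y_1+\dots+Y_4$. By exchangeability, $Y_1+Y_2$, $Y_1+Y_3$ and $Y_2+Y_3$ have the same entropy given $s$, and any two of them have conditional mutual information $D_{w+-}-D_{w-+}\ge0$. Their sum is zero. So by Proposition 2.1 the conditional laws of $X_{w+-}$ lie at average distance at most $33(D_{w+-}-D_{w-+})$ from subspaces of $V$.

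The identity $d[X;\mu_U]=\mathbf H(X\bmod U)+\frac12(\dim U-\mathbf H(X))$ shows that $\mathbf H(X\bmod U)$ and $\dim U-\mathbf H(X)$ are both at most $2d[X;\mu_U]$. Therefore $R_{w+-}\ge\delta D_{w+-}-198(D_{w+-}-D_{w-+})$, and so $D_{w+-}\ge(1+\beta)D_{w-+}-\zeta$. With (1) this gives
$$D_{w+-}+D_{w--}\ge(2+\beta)D_{w-}-\zeta.\tag{2}$$
Iterating (1) and (2) we get
$$(2+\beta)^iD_{--}-O_i(\zeta)\le\sum_{|w|=i}D_{-w-}\le2^iD_-+O_i(\zeta).$$
For a suitable $i=i(\delta)$ it follows that $D_{--}\le\frac\beta4D_-+O_\delta(\zeta)$. Now (2) for the empty word yields $D_{+-}\ge(2+\frac34\beta)D_--O_\delta(\zeta)$. The lemma follows with $j=i+2$. ∎

*Proof of Proposition 2.2.* A *state* consists of a subspace $V$ and a random pair $(x,z)$, where each of $x,z$ lies in a fixed coset of $V$ and $z\in\operatorname{supp}\nu$. Put $y=x+z$ and
$$\Phi=\dim V-\mathbf H(x)-M\big(\mathbf I(x;z)+\mathbf I(y;z)\big)-M'\,\mathrm{KL}(z).$$
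Here $M'$ will be large in terms of $\delta$, and $M$ large in terms of $M'$. It suffices to show that $\Phi\le0$ for all states. By compactness some state maximizes $\Phi$. Suppose that its value $\Phi_0$ is positive.

Let $x_1,x_2,\dots$ be copies of $x$ which are independent given $z$. Put $a_m=(x_1+x_i)_{2\le i\le m}$ and
$$\ell_m=(m-1)\dim V-\mathbf H(a_m),\qquad \tau_m=m\mathbf H(x)-\mathbf H(x_1,\dots,x_m),\qquad k_m=\mathbf I(a_m;z).$$
The variables $x_i+z$ have the same differences $a_m$. So the chain rule gives
$$\dim V-\mathbf H(x_1\mid a_m)=m(\dim V-\mathbf H(x))+\tau_m-\ell_m,$$
$$\mathbf I(x_1;z\mid a_m)=m\mathbf I(x;z)-\tau_m-k_m,\qquad \mathbf I(x_1+z;z\mid a_m)\le m\mathbf I(y;z)-k_m.$$
Conditioning on $a_m$ raises the average of $\mathrm{KL}(z)$ by $k_m$. Hence the states obtained by conditioning $(x_1,z)$ on $a_m$ have average value at least
$$\Phi_0-\ell_m+(m-1)\big(\Phi_0+M'\mathrm{KL}(z)\big)+M(\tau_m+k_m).\tag{3}$$
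By maximality,
$$\ell_m\ge(m-1)\big(\Phi_0+M'\mathrm{KL}(z)\big)+M(\tau_m+k_m).\tag{4}$$

*Choice of a scale.* Cut the sequence $(x_i)$ into blocks of length $m$, and regard each block as a pair like $(x_1,a_m)$. Let $\omega_m$ be the number $D_-$ for these pairs. Then $D_{+-}=\omega_{2m}$, and $\omega_1=\ell_2>0$. If $a'_m$ belongs to the second block, then $\ell_{2m}=2\ell_m+\mathbf I(a_m;a_m')+\omega_m$ and $\mathbf I(a_m;a'_m)\le\tau_{2m}-2\tau_m$. Thus
$$\ell_{2m}-\tau_{2m}\le2(\ell_m-\tau_m)+\omega_m.$$
Choose $m=2^i$ so as to maximize $\omega_m/(2+\beta/2)^i$, and put $\omega=\omega_m>0$. Summing the last inequality, and using $\tau_{m'}\le\ell_{m'}/2$ from (4), we get
$$\ell_{m'}\le C_1\omega\qquad\text{for all powers of two }m'\le2^jm,\tag{5}$$
where $C_1$ depends only on $\delta$. Apply Lemma 2.3 with $\tau=\tau_{2^jm}\le C_1\omega/M$. For large $M$ it gives a word $w$ with $R_w\ge c_1\omega/2$.

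*Finding a subspace.* There is a set $J$ of indices such that adding a common vector $v$ to all $x_i$, $i\in J$, fixes $s_w$ and adds $v$ to $X_w$. Indeed, start with the first block, keep $J$ at each letter $-$, and join it with its copy at each letter $+$. The size $m'$ of $J$ is a power of two. Relabel so that $J=\{1,\dots,m'\}$, and put $a=a_{m'}$. By linearity, $s_w$ and $X_w+x_1$ are functions of $a$ and the $x_i$ with $i\notin J$.

Let $e$ be a copy of $(x_i)_{i\notin J}$, sampled given $(x_i)_{i\in J}$ and otherwise independently of $z$. Then $\mathbf I(e;x_1,a,z)\le\tau$. Moreover there is a subspace $U\le V$, depending on $(a,e)$, such that
$$\mathbb E(\delta r-2h)\ge c_1\omega/2.\tag{6}$$
Here $r=\dim V/U$, and $h$ is the entropy of $x_1\bmod U$ given the value of $(a,e)$.

Condition $(x_1,z)$ on $(a,e)$. The additional conditioning on $e$ raises each of the three penalty terms by at most $\tau$. So by (3)–(5) the resulting states have average value at least $\Phi_0-4C_1\omega$. Their average $\mathrm{KL}$ is at most $2C_1\omega/M'$.

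*Passing to the subspace.* Consider one of these states, denoted again by $(x,z)$, and let $\pi$ be reduction modulo $U$. Conditioning on $(\pi x,\pi z)$ produces states with subspace $U$. On average, the term $\dim V-\mathbf H(x)$ falls by at most $r$, and $\mathrm{KL}(z)$ rises by at most $2r$. The term $\mathbf I(x;z)$ does not rise. The term $\mathbf I(y;z)$ falls by at least
$$\mathbf I(\pi y;\pi z)\ge\mathbf H(\pi z)-h\ge\delta r-\mathrm{KL}(z)-h.$$
The last inequality holds because each coset of $U$ has $\nu$-measure at most $2^{-\delta r}$.

If $M\delta/2\ge1+2M'$, then $\Phi$ therefore rises by at least $M(\delta r/2-h-\mathrm{KL}(z))$. By (6), the final states have average value at least
$$\Phi_0-4C_1\omega+M\omega\,(c_1/4-2C_1/M').$$
For large $M'$ and $M$ this exceeds $\Phi_0$, a contradiction. ∎

*Proof of Theorem 4.* We use the standard duality between entropy and norm inequalities (cf. [CC09]). Let $Q$ be the law of $(x,z)$, let $y=x+z$, and put $D(\cdot)=\dim G-\mathbf H(\cdot)$. Proposition 2.2, applied to $x$ and to $y$, gives
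$$2\,\mathrm{KL}(Q\,\|\,\mu_G\otimes\nu)=D(x)+D(y)+\mathbf I(x;z)+\mathbf I(y;z)+2\mathrm{KL}(z)\ge\tfrac2p\big(D(x)+D(y)\big),$$
where $2/p=1+1/(2M)$. Given $f,g>0$, take $Q$ proportional to $f(x)g(x+z)\nu(z)$. Then
$$\log\langle\nu*f,g\rangle=\mathbb E\log f(x)+\mathbb E\log g(y)-\mathrm{KL}(Q\,\|\,\mu_G\otimes\nu)\le\log\|f\|_p+\log\|g\|_p .$$
As $p<2$, the theorem holds with $q=p/(p-1)$. ∎

*Proof of Corollary 1.2.* Necessity follows by testing on indicators of open subgroups. Conversely, assume the decay condition with $\delta\le1$. For small $\theta>0$ the measure $\theta\nu+(1-\theta)\mu$ is $\delta/2$-spread on every finite quotient. So $\|\nu*f\|_q\le\theta^{-1}\|f\|_2$. ∎

Put $\Lambda_\eta=\{\gamma:\hat\nu(\gamma)^2\ge\eta\}$. By Theorem 4 and Jensen's inequality, convolution with $\nu$ is a contraction from $L^r$ to $L^{rq/2}$ for all $r\ge2$. Iterating this gives the following.

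**Corollary 2.4.** *For every $r\ge2$ there is $t=t(\delta,r)$ such that $\|F\|_r\le\eta^{-t}\|F\|_2$ whenever $\hat F$ is supported in a translate of $\Lambda_\eta$.*

## 3. Spread measures and Gaussian variables

In this section we prove Theorem 5. Suppose that it fails for some $\delta,\tau$, and take an ultraproduct of counterexamples with $k\to\infty$. We obtain a hyperfinite space $G$ with its Loeb measure, an internal $\delta$-spread measure $\nu$, and functions $f,g$ with $\langle\nu*f,g\rangle=0$. Let $\mathcal K$ be the $\sigma$-algebra generated by the internal characters. It suffices to prove
$$\langle\nu*\mathbb E(f\mid\mathcal K),\ \mathbb E(g\mid\mathcal K)\rangle=0,\tag{7}$$
since $\mathbb E(f\mid\mathcal K)$ is an $L^2$-limit of functions $f*\mu_W$ with $W$ of finite codimension.

**Proposition 3.1.** *There is a translation invariant linear space $\mathcal H\subseteq L^2(G)$ of centred, jointly Gaussian variables, independent of $\mathcal K$, such that $\nu*u=0$ for every bounded $u$ with $\mathbb E(u\mid\mathcal K,\mathcal H)=0$.*

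This is in the spirit of the Foiaş–Strătilă theorem [FS68], where a thin spectrum forces a process to be Gaussian. We first show how it implies Theorem 5.

We use Borell's reverse hypercontractive inequality [Bor82] in the following form. Let $X,Y$ be jointly Gaussian standard vectors whose cross-covariance has norm at most $\rho<1$. Then for all $F,F'$ with values in $[0,1]$,
$$\mathbb E\,F(X)F'(Y)\ge\|F\|_{1-\rho}\|F'\|_{1-\rho}\ge(\mathbb EF\cdot\mathbb EF')^{1/(1-\rho)}.\tag{8}$$
This follows from the scalar case by singular value decomposition and tensorization.

*Proof of Theorem 5.* Choose $\rho<1$ so that a sign whose mean exceeds $\rho$ in modulus has entropy at most $\delta/2$. Let $P$ be a finite orthonormal tuple in $\mathcal H$. We claim that for $\nu$-almost every $s$ the cross-covariance of $P$ and $P(\cdot+s)$ has norm at most $\rho$.

If not, there are unit vectors $Q,Q'$ in the span of $P$, a number $\rho'>\rho$, and an internal set $E$ of positive $\nu$-measure on which $\langle Q(\cdot+s),Q'\rangle\ge\rho'$. Let $\nu'$ be $\nu$ conditioned on $E$, so that $\|\nu'*Q\|_2\ge\rho'$. Any $r$ linearly independent characters have joint entropy at least $\delta r+\log\nu(E)$ under $\nu'$. Hence only finitely many characters satisfy $|\hat\nu'|>\rho$. But $Q$ is orthogonal to all characters, so $\|\nu'*Q\|_2\le\rho$. This proves the claim.

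By Proposition 3.1 we may replace $f,g$ by their conditional expectations given $\mathcal K$ and $\mathcal H$. Approximate these within $\theta$ in $L^2$ by $[0,1]$-valued functions $F,F'$ of finitely many characters and one tuple $P$. Then $\langle\nu*F,F'\rangle\le2\theta$. Apply (8) for each $s$, conditionally on $\mathcal K$, and then use Jensen's inequality. We get
$$\langle\nu*\mathbb E(F\mid\mathcal K),\ \mathbb E(F'\mid\mathcal K)\rangle\le(2\theta)^{1-\rho}.$$
Letting $\theta\to0$ gives (7). ∎

To prove Proposition 3.1 we study additive relations in $\Lambda_\eta$. In the following lemmas all laws and random variables are internal and live on $\hat G^d$ for some finite $d$. The sets $\Lambda_\eta\subseteq\hat G^d$ are defined using $\nu^{\otimes d}$, which is again $\delta$-spread. Constants are standard. "Negligible" means infinitesimal, and "almost surely" means outside an event of negligible probability. To *restrict* is to condition on a non-negligible internal event.

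We write $\sigma'\ll\sigma$ if $\sigma'\le C\sigma$ for some constant $C$, and use the same notation for random variables through their laws. Variables are *quasi-independent* if their joint law is $\ll$ a product of laws. A law $\sigma$ is called

- *admissible* if it is supported in a translate of $\Lambda_\eta$ for some standard $\eta>0$;
- *diffuse* if all its atoms are negligible;
- *prime* if it is diffuse and there are no quasi-independent diffuse $X,Y$ with $X+Y\ll\sigma$;
- *wandering* if there are no $X$ and $\xi\ne0$ with $X\ll\sigma$ and $X+\xi\ll\sigma$.

All four properties pass to laws $\sigma'\ll\sigma$. After a restriction, any given variable is either constant or diffuse.

**Lemma 3.2.**

1. *If $\sigma\ll X$, then a restriction makes $X\ll\sigma$. For quasi-independent variables, a restriction makes the joint law $\ll$ the product of its own marginals.*
2. *A sum of quasi-independent variables, one of which is diffuse, is diffuse.*
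3. *Flats in a translate of $\Lambda_\eta$ have dimension at most $\delta^{-1}\log(1/\eta)$. For each admissible $\sigma$ there is a wandering $\sigma'\ll\sigma$.*
4. *If $m$ is even, the sum of $m$ independent samples from a law on a translate of $\Lambda_\eta$ lies in $\Lambda_{\eta^m/2}$ with probability at least $\eta^m/2$.*
5. *There is $t=t(\delta,r)$ such that for all laws $q_1,\dots,q_r$ and all $\xi$,*
$$N(\xi):=\sum_{x_1+\dots+x_r=\xi,\ x_i\in\Lambda_\eta}\ \prod_i\sqrt{q_i(x_i)}\le\eta^{-t}.$$
*Moreover, let $x$ have law $q_1\otimes\dots\otimes q_r$. The probability that all $x_i\in\Lambda_\eta$ and that $x$ has conditional probability less than $\theta$ given its sum is at most $\sqrt\theta\,\eta^{-t}$.*

*Proof.* (1) Let $p$ be the law of $X$, and condition on $\sigma(X)\ge p(X)/2$. For the second claim, suppose the joint law is $\ll q_1\otimes\dots\otimes q_k$. Repeatedly delete any value $x_i$ whose remaining probability is below $q_i(x_i)/2k$. At most half of the mass is lost.

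(2) Otherwise restrict so that the sum is constant, and apply (1). Under the product of the marginals this constant is taken with negligible probability, a contradiction.

(3) We have $\sum_{\gamma\in\xi+\Gamma}\hat\nu(\gamma)^2\le|\Gamma|\,(\nu*\nu)(\Gamma^\perp)\le|\Gamma|^{1-\delta}$, which gives the first claim. So there is a maximal finite subspace $\Gamma$ which preserves some law $\ll\sigma$. Condition that law on a transversal of $\Gamma$ to get $\sigma'$. If $X,X+\xi\ll\sigma'$ with $\xi\neq0$, then $\xi\notin\Gamma$. Averaging the law of $X$ over $\Gamma+\langle\xi\rangle$ then contradicts maximality.

(4) As $m$ is even, we may assume that the law lives on $\Lambda_\eta$. Then $\mathbb E\,\hat\nu(x_1+\dots+x_m)^2=\mathbb E_{s\sim\nu*\nu}(\mathbb E\,x_1(s))^m\ge\eta^m$.

(5) Let $\hat F_i=1_{\Lambda_\eta}\sqrt{q_i}$. Then $\|N\|_{\ell^2}=\|F_1\cdots F_r\|_2\le\eta^{-t}$ by Hölder's inequality and Corollary 2.4. If $p$ is the law of the sum, the probability in question is at most $\sum_\xi\sqrt{\theta p(\xi)}\,N(\xi)\le\sqrt\theta\,\|N\|_{\ell^2}$. ∎

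**Lemma 3.3.** *Let $\sigma$ be admissible, prime and wandering, and let $k$ be finite. For independent samples $x_1,\dots,x_k$ from $\sigma$, almost surely*
$$\sigma^{*k}(x_1+\dots+x_k)\le2\,k!\prod_i\sigma(x_i).$$

*Proof.* Let $x'$ be a conditionally independent copy of $x=(x_1,\dots,x_k)$ given the sum. It suffices to show that $x'$ is almost surely a permutation of $x$. Suppose not. By Lemma 3.2(5) we may also require that $x'$ has conditional probability at least some standard $\theta>0$. Choosing one such $x'$ for each $x$, we obtain a non-negligible set $E$ and an internal map $\Psi=(\Psi_1,\dots,\Psi_k)$ on $E$. It preserves the sum, and $\Psi(x)$ is never a permutation of $x$. It sends $\sigma^{\otimes k}|_E$ to a measure bounded by $\theta^{-1}\sigma^{\otimes k}$.

We claim that $\Psi(x)=\sum_i\psi_i(x_i)$ on a non-negligible subset of $E$, for suitable functions $\psi_i$. Let $m$ be a large even integer; the constants $C$ below do not depend on it. Fill an $m\times k$ array with independent samples from $\sigma$. With probability at least $C^{-m}$ all rows lie in $E$. In that case let $W$ be the sum of $\Psi$ over the rows.

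The law of $W$ is at most $C^m(\sigma^{*m})^{\otimes k}$, and the entries of $W$ add up to the sum $Z$ of the whole array. By Lemma 3.2(4), $W\in\Lambda_{C^{-m}}$ with probability at least $C^{-m}$. So by Lemma 3.2(5), with a larger $C$, the probability is at least $C^{-m}$ that $W$ is defined and belongs to a list of $C^m$ values determined by $Z$.

Now permute each column at random. This preserves $Z$ and the law of the array. By Cauchy–Schwarz, with probability at least $C^{-3m}$ both arrays have all rows in $E$ and give the same $W$. Call a row *scattered* if its entries are sent to $k$ different rows. If no row is scattered, then two of the column permutations agree in at least $m/k^2$ places. This has probability at most $k^2/\lceil m/k^2\rceil!$, which is less than $C^{-3m}/2$ for large $m$.

Hence some fixed rearrangement scatters a row and gives the same $W$ with non-negligible probability. Fix suitable values of all the other rows. The equality of the two values of $W$ is then the claimed identity.

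Restrict so that each coordinate of each $\psi_i(x_i)$ is constant or diffuse. Since $\Psi_j\ll\sigma$ and $\sigma$ is prime, $\Psi_j$ is then a function of a single variable $x_{i(j)}$. The quasi-independent variables $x_i+\sum_{j:\,i(j)=i}\Psi_j$ add up to zero. By Lemma 3.2(2), a further restriction makes all of them constant. As each $x_i$ is diffuse, $j\mapsto i(j)$ is onto, hence bijective. So $\Psi_j=x_{i(j)}+\xi_j$, and all $\xi_j$ vanish because $\sigma$ is wandering. Thus $\Psi(x)$ is a permutation of $x$, a contradiction. ∎

By Zorn's lemma, fix a maximal family $\mathcal B$ of admissible, prime, wandering laws on $\hat G$ such that no distinct $\sigma,\sigma'\in\mathcal B$ admit $X$ and $\xi$ with $X\ll\sigma$ and $X+\xi\ll\sigma'$. Call a tuple *paired* if its entries can be split into pairs of equal elements.

**Lemma 3.4.** *Let $\sigma_1,\dots,\sigma_r\in\mathcal B$ and $\xi\in\hat G$. Give each solution of $x_1+\dots+x_r=\xi$ the weight $\prod_i\sqrt{\sigma_i(x_i)}$. Then the solutions which are not paired have negligible total weight.*

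*Proof.* The total weight is finite by Lemma 3.2(5). Suppose that it is not negligible, and normalize it to a law for $x=(x_1,\dots,x_r)$. The same lemma gives $\mathbb P(x_i\in E)\le C\sqrt{\sigma_i(E)}$ for all $E$. So after a restriction $x_i\ll\sigma_i$ for all $i$. We may also assume that every partial sum of the $x_i$ is constant or diffuse.

Split the indices into minimal blocks with constant sum. There are no blocks of size one. In a block of size two the entries are equal, by the definition of $\mathcal B$. So some block has size at least three. Sum out the other blocks, using Lemma 3.2(5). We may then assume that $r\ge3$, that all proper non-empty partial sums are diffuse, and that the law $p$ of $x$ satisfies $p(x)\le C\prod_i\sqrt{\sigma_i(x_i)}$.

The law $p$ is prime. Indeed, let $a+b\ll p$ with $a,b$ quasi-independent and diffuse. Restrict so that all their coordinates are constant or diffuse. Since $\sigma_i$ is prime, exactly one of $a_i,b_i$ is diffuse. The set $I$ of indices for which it is $a_i$ is proper and non-empty. Now $\sum_ia_i$ differs by a constant from $\sum_{i\in I}(a_i+b_i)$, so it is diffuse. By Lemma 3.2(2), $\sum_ia_i+\sum_ib_i$ is diffuse. But this sum is constant.

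By Lemma 3.2(3) we may assume that $p$ is also wandering. Let $X=(X_1,\dots,X_r)$ be the sum of $m$ independent samples $x^{(l)}$ from $p$, with $m$ even. Almost surely the $x_i^{(l)}$, $l\le m$, are distinct, so $\sigma_i^{*m}(X_i)\ge m!\prod_l\sigma_i(x_i^{(l)})$. Together with Lemma 3.3 this gives, almost surely,
$$p^{*m}(X)\le2C^m(m!)^{1-r/2}\prod_i\sqrt{\sigma_i^{*m}(X_i)}.$$
Sum this over those values of $X$ in $\Lambda_{C^{-m}}$ for which it holds. By parts (4) and (5) of Lemma 3.2 we get $(m!)^{r/2-1}\le C^m$, with a new constant $C$ independent of $m$. This is false for large $m$. ∎

**Lemma 3.5.** *Let $\sigma$ be an admissible diffuse law on $\hat G$. There are $\sigma_1,\dots,\sigma_k\in\mathcal B$, disjoint internal sets $\Omega_1,\dots,\Omega_k\subseteq\hat G$, an element $\xi$ and a constant $c>0$ such that*
$$\sigma(\xi+a_1+\dots+a_k)\ge c\prod_i\sigma_i(a_i)$$
*on a subset of $\prod_i\Omega_i$ which is not negligible for $\bigotimes_i\sigma_i$.*

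*Proof.* Consider quasi-independent diffuse $a_1,\dots,a_k$ with $\sum a_i\ll\sigma$. By Lemma 3.2(1) we may assume that their joint law is $\ll$ the product of its marginals. Its support is then non-negligible for that product. By repeated Cauchy–Schwarz, the support contains a box $\prod_i\{b_i,b_i'\}$ with the $b_i+b'_i$ linearly independent. So Lemma 3.2(3) bounds $k$, and we take $k$ maximal.

Then each $a_i$ is prime. For if $b+b'\ll a_i$ were a decomposition, we could sample the other variables given $a_i=b+b'$ and obtain $k+1$ summands. Some section of the support in direction $i$ is non-negligible and lies in a translate of $\operatorname{supp}\sigma$. So by successive restrictions we can make each $a_i$ admissible, and then wandering. By maximality of $\mathcal B$, further restrictions and translations give $a_i\ll\sigma_i\in\mathcal B$ and $\xi+\sum a_i\ll\sigma$.

The $a_i$ are almost surely distinct. Using a random partition of $\hat G$, we find disjoint sets $\Omega_i$ such that we can restrict to $a_i\in\Omega_i$ for all $i$. After one more restriction the joint law $p$ is $\ll\bigotimes\sigma_i$. The set on which $p\ge\frac12\bigotimes\sigma_i$ has $p$-measure at least $\frac12$ and has the required properties. ∎

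The remaining step follows the diagram proof of the fourth moment theorem (cf. [NP05]) and the decomposition of Gaussian polynomials into regular ones in [DS14].

*Proof of Proposition 3.1.* Take $\sigma_i\in\mathcal B$, disjoint internal sets $\Omega_i$, and a bounded internal function $h$ on $\Omega_1\times\dots\times\Omega_k$. Define the *form*
$$P_h(x)=\sum_aT_h(a)\,a_1(x)\cdots a_k(x),\qquad T_h(a)=h(a)\prod_i\sqrt{\sigma_i(a_i)}.$$
Expand a moment $\mathbb E[\xi P_{h_1}\cdots P_{h_r}]$ of arbitrary forms, where $\xi$ is a character. By Lemma 3.4 only paired tuples contribute. By diffuseness, tuples paired in two different ways are negligible. So up to a negligible error the moment is zero if $\xi\ne0$. If $\xi=0$, it is the sum, over all perfect matchings of the indices, of the corresponding contractions of the tensors $T_{h_j}$.

Two indices of the same tensor are never matched, since its sets $\Omega_i$ are disjoint. So by Cauchy–Schwarz each contraction is at most $\prod_j\|h_j\|_2$ in modulus. Hence $h\mapsto P_h$ extends to the Loeb space $L^2(\bigotimes\sigma_i|_{\Omega_i})$, and maps it continuously into every $L^r(G)$ with $r<\infty$.

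Call $h$ in this space *regular* if it is orthogonal to all products $h'\otimes h''$, for every splitting of the variables into two non-empty groups. Let $\mathcal H$ be the span of all $P_h$ with $h$ regular. Translation by $s$ multiplies $h$ by $\prod_ia_i(s)$, so $\mathcal H$ is invariant. Since $P_{h'\otimes h''}=P_{h'}P_{h''}$, induction on $k$ shows that all forms are measurable with respect to $\mathcal H$.

Suppose that a bounded internal $h$ is within $\theta$ of a regular function. For any splitting of the variables, $T_h$ is a matrix of operator norm at most $\theta$, up to a negligible error. This is because singular functions of a bounded kernel, for a non-negligible singular value, are bounded.

Now consider a matching in which some tensor is joined to two different tensors. Contracting it first with one of them, we see that the matching contributes $O(\theta)$. So for regular forms the only matchings which contribute are those which pair off whole tensors. This is Wick's formula. Together with the vanishing of the moments for $\xi\neq0$, it shows that $\mathcal H$ is jointly Gaussian and independent of $\mathcal K$.

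Finally let $u$ be bounded with $\mathbb E(u\mid\mathcal K,\mathcal H)=0$, and represent it by a bounded internal function. It is orthogonal to all characters $\xi$ and all functions $\xi P_h$. Suppose that $\hat u^2$ has non-negligible mass on some $\Lambda_\eta$. Normalizing this mass gives an admissible diffuse law. Apply Lemma 3.5 to it. Let $h(a)$ be the sign of $\hat u(\xi+\sum a_i)$ on the set found there, and zero elsewhere. Then $\langle u,\xi P_h\rangle$ is not negligible, a contradiction. Thus $\|\nu*u\|_2^2\le\eta\|u\|_2^2$ for all standard $\eta>0$. ∎

## 4. Finer structure of the complement of a sumset

From now on $G=\mathbb F_2^n$, $f=1_A$, $g=1_B$ and $S=G\setminus(A+B)$. For $E\subseteq\hat G$ put $\sigma(E)=\sum_{\gamma\in E}\hat f(\gamma)^2$. Call a flat $s+V$ *$\delta$-rich* if some $\delta$-spread measure $\nu$ on $V$ satisfies $s+\operatorname{supp}\nu\subseteq S$.

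The next proposition says that rich flats are not in general position. Either many characters of $f$ are nearly constant on the flat, or its direction has small rank on a random subspace of $\hat G$ which is common to all the flats.

**Proposition 4.1.** *For each $\varepsilon\in(0,1)$ there is $c\in(0,1)$ such that the following holds for all $\delta,\kappa>0$ and $n\ge n_0(\varepsilon,\delta,\kappa)$. Let $\Delta$ be a proper subspace of $\hat G$ and put $H=\Delta^\perp$. Then there are a union $N_\Delta$ of cosets of $H$, of density at most $\varepsilon$, and a random subspace $\Gamma\supsetneq\Delta$, with this property. Every $\delta$-rich flat $s+V$ with $V\le H$, $s\notin N_\Delta$ and $f*g*\mu_H(s)\ge\varepsilon$ satisfies one of the following.*

- **(I)** *Some $V'\le V$ with $\dim V/V'\le\sqrt n$ has $\sigma(V'^\perp\setminus\Delta)\ge c$.*
- **(II)** $\mathbb P\big(\operatorname{rk}_V\Gamma\le\kappa\dim(\Gamma/\Delta)\big)\ge c$.

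It is essential that $c$ does not depend on $\delta$ or $\kappa$. The subspace $\Gamma$ comes from the following lemma, in which $d_V(y)$ denotes the density of $X$ in $y+V$.

**Lemma 4.2.** *Let $c,\kappa\in(0,1)$, let $K\ge1$, and let $n$ be sufficiently large. Let $X$ have density at most $n^{-1/3}$ in a space $H$ of dimension at most $n$. Let $y$ have law at most $K\mu_X$, and let $V\le H$ be an independent random subspace with $\mathbb P(d_V(y)\ge1/K)\ge c$. Then some non-zero $\Gamma\le\hat H$ satisfies $\mathbb P(\operatorname{rk}_V\Gamma\le\kappa\dim\Gamma)\ge c/4$.*

*Proof.* Suppose not, and let $\tau$ be small in terms of $c$ and $\kappa$. For a number $\theta$ write $\theta'=\tau\theta^2/2K$. By the pigeonhole principle there is $\theta\le1/K$, bounded below in terms of $K$ and $\tau$, with $\mathbb P(\theta'^2\le d_V(y)<\theta)\le\tau$.

Take $k=\lceil32\ln n/(c\kappa)\rceil$ independent copies $V_i$ of $V$, and let $b_i=b_i(y)$ be the indicator of $d_{V_i}(y)\ge\theta$. Given the $V_i$ and the vector $b=(b_i)$, define
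$$\ell(U)=\dim U-\mathbf H(y\mid y\bmod U),$$
the entropy being taken in the conditional law. The function $\ell$ on subspaces is non-negative and submodular, with $\ell(0)=0$ and $\ell(H)\ge\frac13\log n$. We estimate $\mathbb E\sum_ib_i\ell(V_i)$ in two ways.

*Upper bound.* Fix $i,j$ and put $U=V_i+V_j$. In a coset of $U$ where $X$ has density $d$, the events $b_i=1$ and $b_j=1$ are independent for the uniform measure, and each has measure at most $d/\theta$. Hence
$$\mathbb P(b_i=b_j=1,\ d_U(y)<\theta')\le K\theta'/\theta^2=\tau/2.$$
Also $\mathbb P(d_{V_j}(y)<\theta'd_U(y))\le K\theta'\le\tau/2$.

Let $y'$ be a conditionally independent copy of $y$ given $y+V_i$. Since $d_U(y')=d_U(y)$, these bounds and the choice of $\theta$ give $\mathbb P(b_i(y)=b_j(y)=1,\ b_j(y')=0)\le2\tau$. A bit with mean $q$ has entropy at most $2\sqrt{q(1-q)}$. So the cosets of $V_i$ with $b_i=1$ contribute on average at most $3\sqrt\tau$ to the entropy of $b_j$ given $y+V_i$.

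Without the conditioning on $b$, the expectation of $b_i\ell(V_i)$ would be at most $\log(K/\theta)$, by the chain rule for relative entropy with respect to $\mu_X$. The conditioning adds at most $3k\sqrt\tau$. Thus
$$\mathbb E\sum_ib_i\ell(V_i)\le k\log(K/\theta)+3k^2\sqrt\tau.\tag{9}$$

*Lower bound.* We maintain subspaces $H=U_0\supseteq U_1\supseteq\cdots$, starting from $U_r=0$ for $r\ge1$. For each $i$ with $b_i=1$ in turn, replace all $U_r$, $r\geq1$, simultaneously by
$$U_r'=U_{r-1}\cap(U_r+V_i).$$
Submodularity gives $\ell(U_r')\le\ell(U_{r-1})+\ell(U_r+V_i)-\ell(U_{r-1}+V_i)$. Summing over $r$ shows that $\sum_{r\ge1}\ell(U_r)$ grows by at most $\ell(V_i)$.

Put $v_r=\operatorname{rk}_{V_i}U_r^\perp$. Then $\operatorname{codim}U'_r=\operatorname{codim}U_r-v_r+v_{r-1}$. So $\Psi=\sum_{r\ge1}2^{-r}\operatorname{codim}U_r$ falls by $\frac12\sum_r2^{-r}v_r$.

With probability at least $c/2$, the point $y$ satisfies $\mathbb P_V(d_V(y)\ge\theta)\ge c/2$. Fix such a $y$. By our supposition, the expectation of $b_iv_r$ given the past is at least $\frac{c\kappa}4\operatorname{codim}U_r$. So at the end $\mathbb E\Psi\le n(1-c\kappa/8)^k\le n^{-3}$. With probability at least $\frac12$ we then have $\Psi<1/n$, and hence $U_r=H$ for all $r\le\log n$. Therefore
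$$\mathbb E\sum_ib_i\ell(V_i)\ge\frac c{12}\lfloor\log n\rfloor\log n.$$
For small $\tau$ and large $n$ this contradicts (9). ∎

*Proof of Proposition 4.1.* Put $\tau=(\varepsilon/12)^2$ and $c=\tau^8/8$. Let $k$ be given by Theorem 5, and put $\lambda=\tau2^{-k}$.

For $\gamma\in\hat H=\hat G/\Delta$, let $a_x(\gamma)$ and $b_x(\gamma)$ be the moduli of the Fourier coefficients of $f$ and $g$ on $x+H$. Then $\bar\sigma(\gamma):=\mathbb E_xa_x(\gamma)^2=\sigma(\gamma+\Delta)$. Put $K=9\varepsilon^{-4}$. By Cauchy–Schwarz, the mean over $s$ of
$$\mathbb E_x\sum_{\gamma:\ a_x(\gamma)^2>K\bar\sigma(\gamma)}a_x(\gamma)b_{x+s}(\gamma)\tag{10}$$
is at most $K^{-1/2}=\varepsilon^2/3$. Let $N_\Delta$ be the set of $s$ for which (10) exceeds $\varepsilon/3$.

Let $s+V$ be a flat as in the statement, with spread measure $\nu$. For $\chi\in\hat V$ put $F_\chi(x)=\mathbb E_{v\in V}f(x+v)\chi(v)$. Call $\chi$ *popular at $x$* if the mean of $F_\chi^2$ on $x+H$ is at least $n^{-1/2}$. There are at most $\sqrt n$ such characters. Let $V_x\le V$ be their common kernel; it depends only on $x+H$. Let $m(x)$ be the sum of $F_\chi(x)^2$ over the characters $\chi$ which are not popular at $x$ and satisfy $|F_\chi(x)|\ge\lambda$ and $|\hat\nu(\chi)|\ge\lambda$.

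*Flats with $\mathbb E\,m\le\tau^2$ satisfy* (I). Apply Theorem 5 on $V$ to $f_x=f(x+\cdot)$ and $g_x=g(x+s+\cdot)$, obtaining a subspace $W_x$. Put $f'_x=f_x*\mu_{W_x+V_x}$. Then
$$\|\nu*(f_x*\mu_{W_x}-f_x')\|_2^2\le m(x)+2^k\lambda^2,$$
so $\langle\nu*f'_x,g_x\rangle\le2\tau+\sqrt{m(x)}$. On the set $\{f'_x>\sqrt\tau\}$ the function $f_x*\mu_{V_x}$ is at most $f_x'/\sqrt\tau$. Its integral over the complement is at most $\sqrt\tau$. Hence
$$\mathbb E_x\langle\nu*f_x*\mu_{V_x},g_x\rangle\le4\sqrt\tau=\varepsilon/3.$$

Expand the left side in characters of $H$, on each coset of $H$. The trivial character contributes $f*g*\mu_H(s)\ge\varepsilon$. So
$$\mathbb E_x\sum_{\gamma\ne0,\ \gamma\perp V_x}a_x(\gamma)b_{x+s}(\gamma)\ge2\varepsilon/3.$$
Remove the terms counted in (10) and use Cauchy–Schwarz. For some $x$ we get $K\sigma(V_x^\perp\setminus\Delta)\ge\varepsilon^2/9$, which implies (I).

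*The remaining flats satisfy* (II). Index them by $j$, and take any probability distribution on the indices. By the minimax theorem it suffices to find one $\Gamma\supsetneq\Delta$ with $\mathbb P_j(\operatorname{rk}_{V_j}\Gamma\le\kappa\dim\Gamma/\Delta)\ge c$. Choose a coset of $H$ on which $\mathbb E_jm_j$ has mean at least $\tau^2$, and identify it with $H$.

Put $u_{j,\chi}=F_{j,\chi}1_{\{|F_{j,\chi}|\ge\lambda\}}$. Let $f_j$ be the sum of the $u_{j,\chi}$ over the unpopular $\chi$ with $|\hat\nu_j(\chi)|\ge\lambda$. Since $|F_{j,\chi}|$ is $V_j$-invariant, the spectrum of $u_{j,\chi}$ consists of extensions of $\chi$. So $\langle f,f_j\rangle=\|f_j\|_2^2$ is the mean of $m_j$. Consequently $\mathbb E\langle f_i,f_j\rangle\ge\tau^4$ for independent $i,j$.

Let $\Pi_j$ be the projection onto the characters of $H$ with $|\hat\nu_j|\ge\lambda$. As $\Pi_jf_j=f_j$, we get
$$\mathbb E\|\Pi_jf_i\|_2^2\ge\tau^8\ge\tau^8\,\mathbb E\|f_i\|_2^2.$$
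Both sides split over the summands of $f_i$, which have disjoint spectra. So some non-zero summand $u=u_{i,\chi}$ satisfies $\mathbb E_j\|\Pi_ju\|_2^2\ge\tau^8\|u\|_2^2$.

Since $\chi$ is unpopular, the support $X$ of $u$ has density at most $\lambda^{-2}n^{-1/2}\le n^{-1/3}$. Let $y$ have law proportional to $u^2$; this law is at most $\lambda^{-2}\mu_X$. The operator $\Pi_j$ acts on each coset of $V_j$ separately. On a coset where $X$ has density $\theta$, Corollary 2.4 and duality give
$$\|\Pi_ju\|_2\le C\|u\|_{4/3}\le C\theta^{1/4}\|u\|_2,\qquad C=C(\delta,\lambda).$$
Hence $\mathbb P(d_{V_j}(y)\ge\theta_0)\ge\tau^8/2$ for some $\theta_0=\theta_0(\delta,\varepsilon)>0$. Lemma 4.2 supplies the required subspace $\Gamma/\Delta$. ∎

## 5. Finding the flats

Suppose that $\dim(E\cap V^\perp)\ge2\delta n$ for a subspace $E\le\hat G$. Then a coset of $V$ meets at most a fraction $2^{-2\delta n}$ of the cosets of $E^\perp$. So if this holds for each of $2^{\delta n}$ flats, almost every coset of $E^\perp$ avoids all of them. The next lemma produces such a subspace $E$.

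**Lemma 5.1.** *For all $c,\varepsilon\in(0,1)$ there are $\kappa,\delta>0$ such that the following holds for large $n$. Let $\dim H\le n$, and let $\Gamma$ be a random subspace of $\hat H$ with*
$$\mathbb P\big(\Gamma\neq0,\ \dim(\Gamma\cap E)\ge\tfrac12\dim\Gamma\big)\le c/100\qquad\text{whenever }\dim E\le\varepsilon n.\tag{11}$$
*Let $\mathcal V$ be a family of at most $2^{\delta n}$ subspaces $V\le H$, each with $\mathbb P(\Gamma\ne0,\ \operatorname{rk}_V\Gamma\le\kappa\dim\Gamma)\ge c$. Then there is $E\le\hat H$ with $\dim E\le\varepsilon n$ and $\dim(E\cap V^\perp)\ge2\delta n$ for all $V\in\mathcal V$.*

When $\Gamma$ is large we can afford only a few samples, so a union bound over $\mathcal V$ is not available. Instead we describe each $V$ by means of a second, "ghost" sample, a device which goes back to [VC71].

*Proof.* Choose $t$, $L$, $1/\rho$, $R$, $1/\kappa$ in this order, each a sufficiently large integer. Call $\Gamma\neq0$ *active* for $V$ if $\operatorname{rk}_V\Gamma\le\kappa\dim\Gamma$, and *large* if $\dim\Gamma\ge1/\kappa$. We treat two subfamilies of $\mathcal V$, spending $\varepsilon n/2$ dimensions on each.

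First consider those $V$ for which $\Gamma$ is active and not large with probability at least $c/2$. Such a $\Gamma$ is contained in $V^\perp$. Take $\lfloor\varepsilon n/2\rfloor$ samples of $\Gamma$, and from each choose a vector outside the span of the earlier choices, if there is one. By (11), each step adds a new vector of $V^\perp$ with conditional probability at least $c/3$. For small $\delta$, Chernoff's inequality and a union bound finish this case.

For the remaining $V$, the subspace $\Gamma$ is active and large with probability at least $c/2$. Give each large $\Gamma$ a random *level* $i=\lfloor\log_R\dim\Gamma\rfloor-a$, with $a$ uniform in $\{1,\dots,L\}$, and put $v=R^i$. Then $i\ge1$ and $Rv\le\dim\Gamma\le R^{L+1}v$. Let $P$ be the resulting measure on pairs $(\Gamma,i)$; it has mass at most one.

Put $b=\varepsilon n/8$. Take independent Poisson processes of *real* pairs and *ghost* pairs, with intensities $bv^{-1}dP$ and $\rho nv^{-1}dP$. Go through the real pairs in random order. From each $\Gamma$ choose $v$ vectors which are independent modulo the earlier choices. If this is impossible, call the pair a *failure*. Let $E$ be the span of all chosen vectors.

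Fix $V$. Let $W_i\le H$ be the annihilator of the active ghosts of level at least $i$, so that $W_0\le W_1\le\cdots$. Call $(\Gamma,i)$ *tame* if
$$\operatorname{rk}_{W_{i'}}\Gamma\le R^{i'}/\rho^2\qquad\text{for all }i\le i'<\lfloor\log_R\dim\Gamma\rfloor.$$
We make three observations. Expectations in them are over the ghosts.

(a) Each active ghost has $\operatorname{rk}_V\Gamma\le\kappa R^{L+1}v$. So $\mathbb E\dim V/(V\cap W_0)\le\kappa R^{L+1}n$.

(b) For each active ghost $(\Gamma,i)$, compute $\operatorname{rk}_{W_i}\Gamma$ with that ghost left out. These numbers add up to at most $n$, as one sees by listing the ghosts in order of decreasing level. The Mecke formula for Poisson processes therefore gives
$$\mathbb E\int_{\rm active}v^{-1}\operatorname{rk}_{W_i}\Gamma\,dP\le1/\rho.$$
By Markov's inequality and a union bound over the $L$ levels of $\Gamma$, we get $\mathbb E\,P(\text{tame})\ge c/2-L\rho$.

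(c) Let $\operatorname{cost}_i(U)$ be the $P$-integral of $\min(1,v^{-1}\operatorname{rk}_U\Gamma)$ over the tame pairs of level $i$. For each $\Gamma$ there is at most one $i$ such that $(\Gamma,i)$ is tame and $(\Gamma,i-1)$ is not. If $(\Gamma,i-1)$ is tame, then $\operatorname{rk}_{W_{i-1}}\Gamma\le v/(R\rho^2)\le v/L$. Thus $\sum_i\operatorname{cost}_i(W_{i-1})\le2/L$. Let $U_i\le W_i$ maximize $\dim U-tn\operatorname{cost}_i(U)$. The cost is subadditive, so comparison with $U_i+W_{i-1}$ and with $W_{i-1}$ gives
$$\sum_i\dim\big((U_i+W_{i-1})/U_i\big)\le\frac{2tn}L,\qquad\sum_i\operatorname{cost}_i(U_i)\le\frac2L+\frac1t.$$

On pairs of level $i$ put $\varphi_i=1_{\rm tame}\cdot(1-\min(1,v^{-1}\operatorname{rk}_{U_i}\Gamma))$. Consider the span of the vectors chosen from tame real pairs. To bound its rank on $V$, first replace $V$ by $W_0$. Then, for the vectors of level $i$, replace $W_0\le W_{i-1}$ by $U_i$. This gives
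$$\dim(E\cap V^\perp)\ge\sum_{\rm real}v\varphi_i-\sum_{\rm failures}v-\dim V/(V\cap W_0)-\frac{2tn}L.\tag{12}$$

The function $\varphi_i$ depends only on which of the $g_i$ ghosts of level at least $i$ are active. So, given the ghosts, it is one of $2^{g_i}$ functions, whatever $V$ is. For any function with values in $[0,1]$, its sum $\Sigma$ over a Poisson process satisfies $\mathbb E\exp(\frac12\mathbb E\Sigma-\Sigma)\le1$. Let $Z_i$ be the largest positive part of $\frac12\mathbb E\Sigma-\Sigma$ among our $2^{g_i}$ functions, the sums being over the real pairs. Given the ghosts, $Z_i$ has mean at most $g_i+1$. Hence $Z=\sum_iR^iZ_i$, which does not depend on $V$, has mean at most $2(\rho+1/R)n$.

The sum of $v$ over the real pairs has mean at most $b$. By (11), its sum over the failures which occur while the span has dimension at most $\varepsilon n$ has mean at most $bc/100$. So by Markov's inequality we can fix the real pairs in such a way that
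$$\sum_{\rm real}v\le4b=\varepsilon n/2,\qquad\sum_{\rm failures}v\le bc/25,\qquad\mathbb E_{\rm ghosts}Z\le8(\rho+1/R)n.$$
For each $V$, average (12) over the ghosts. By (a)–(c), $\dim(E\cap V^\perp)$ is at least
$$\frac b2\Big(\frac c2-L\rho-\frac2L-\frac1t\Big)-\frac{bc}{25}-\Big(8\rho+\frac8R+\kappa R^{L+1}+\frac{2t}L\Big)n\ \ge\ \frac{bc}8.$$
This is at least $2\delta n$ when $\delta$ is small. ∎

We also need to cover $S$ by rich flats. Passing to spread pieces is a familiar step (cf. [KM23]). We use a fractional version, because it can be iterated without loss.

**Lemma 5.2.** *For each flat $C$ there are weights $y_{C'}\ge0$ on the $\delta$-rich flats $C'\subseteq C$ such that $\sum y_{C'}|C'|^\delta\le|C|^\delta$ and $\sum_{C'\ni s}y_{C'}\ge1$ for all $s\in S\cap C$.*

*Proof.* This is clear if $C$ is rich or misses $S$, and in particular for points. Otherwise every measure $\nu$ on $S\cap C$ with $\nu(C')\le|C'|^\delta$ for all flats $C'\subsetneq C$ has mass less than $|C|^\delta$. Linear programming duality then gives weights on the proper subflats which satisfy both inequalities. Apply induction to these subflats. ∎

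*Proof of Theorem 3.* Let $\varepsilon\in(0,1)$, let $c$ be given by Proposition 4.1, and put $T=\lfloor c\varepsilon n/10^4\rfloor$. Let $\kappa',\delta'$ be given by Lemma 5.1 for the parameters $c/8$ and $\varepsilon'=c^2\varepsilon/10^8$. Put
$$\kappa=\min(\kappa'/2,\,1/4),\qquad\delta=\min(\delta'/4,\,c^2\varepsilon/10^7).$$

*Step 1: a flag in $\hat G$.* Start with the span of the characters with $|\hat f|\ge\varepsilon^2$. Enlarge it by at most $2T$ dimensions whenever this increases $\sigma$ by more than $c/1000$. We reach a subspace $\Delta_0$ of dimension at most $\varepsilon n/4$ such that
$$\sigma(E\setminus\Delta_0)\le c/1000\qquad\text{whenever }E\supseteq\Delta_0\text{ and }\dim E/\Delta_0\le2T.\tag{13}$$
For all $\Delta\supseteq\Delta_0$ we have $\|f*g-f*g*\mu_{\Delta^\perp}\|_2\le\varepsilon^2$.

For $0\le t<T$ let $\Gamma_t$ be the random subspace which Proposition 4.1 attaches to $\Delta_t$, and put $u_t=\dim\Gamma_t/\Delta_t$. For $E\supseteq\Delta_t$ define
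$$F_t(E)=\sum_{i\le t}\mathbb E\,\frac{\dim\big((\Gamma_i\cap E)/\Delta_i\big)}{u_i},$$
and let $\Delta_{t+1}\supseteq\Delta_t$ maximize $F_t(E)-\dim E$. Since $F_t(\Delta_t)=F_{t-1}(\Delta_t)$, telescoping gives $\dim\Delta_T/\Delta_0\le T$. Maximality also gives
$$F_{T-1}(E)-F_{T-1}(\Delta_T)\le\dim E/\Delta_T\qquad(E\supseteq\Delta_T).\tag{14}$$
In the same way, since the last term of $F_t$ is at most one,
$$F_t(E)-F_t(\Delta_t)\le2\dim E/\Delta_t\qquad(E\supseteq\Delta_t).\tag{15}$$

*Step 2: chains of rich flats.* Fix weights as in Lemma 5.2 for every flat, and put $H_t=\Delta_t^\perp$. Given $w\in G$, form chains $C_0\supseteq\dots\supseteq C_T$ of rich flats as follows. The flat $C_0$ comes from the cover of $w+H_0$, and $C_{t+1}$ comes from the cover of $C_t\cap(w+H_{t+1})$. The weight $y$ of a chain is the product of the weights of its terms. Each point of $S\cap(w+H_T)$ lies in the last terms of chains of total weight at least one.

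Let $V_t$ be the direction of $C_t$, and put
$$E_t=\Delta_{t+1}\cap V_t^\perp,\qquad e_t=\dim E_t/\Delta_t,\qquad e=\sum_{t<T}e_t.$$
Let $w$ be uniformly random. Given $w+H_t$, the flat $C_t$ meets $w+H_{t+1}$ with probability $2^{-e_t}$. So the sum of $y|C_t|^\delta2^{e_0+\dots+e_{t-1}}$ over the chains $C_0\supseteq\dots\supseteq C_t$ is a supermartingale. Hence $\mathbb E_w\sum y2^e\le2^{\delta n}$.

Call a time $t<T$ *good* for $w$ if $w\notin N_{\Delta_t}$ and $f*g*\mu_{H_t}(w)\ge\varepsilon$. Call the coset $w+H_T$ *good* if at least $T/2$ times are good and $\sum y2^e\le2^{2\delta n}$. Each time is good for all but $2\varepsilon2^n$ of the points with $f*g\ge2\varepsilon$. So all but $(4\varepsilon+2^{-\delta n})2^n$ of these points lie in good cosets.

Fix a good coset. The chains with $e>3\delta n$ have total weight at most $\frac12$. Sampling the others in proportion to their weights, we cover $S\cap(w+H_T)$ by the last terms of at most $2^{3\delta n}$ chains with $e\le3\delta n$.

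*Step 3: one random subspace for all chains.* Define a random subspace $\Gamma$ of $\hat H_T=\hat G/\Delta_T$ by tossing a fair coin. On heads, take the span of the image of a character drawn from $\sigma$, putting the missing mass at $0$. On tails, take the image of $\Gamma_t$ for a uniform $t<T$ if this image has dimension at least $u_t/2$, and take $0$ otherwise.

By (13) and (14), for $\dim E\le\varepsilon'n$ the probability in (11) is at most $\frac12(c/1000+4\varepsilon'n/T)\le c/800$. Now consider one of our chains. There are two cases.

Suppose that some $C_t$ satisfies (I) for $\Delta_t$, with the subspace $V'$. Split $C_T$ into at most $2^{\sqrt n}$ cosets of $V=V_T\cap V'$. By (13) we have $\sigma(V^\perp\setminus\Delta_T)\ge c/2$. So with probability at least $c/4$ we have $\Gamma\ne0$ and $\operatorname{rk}_V\Gamma=0$.

Otherwise (II) holds at all good times. Call $\Gamma_i$ *active* if $\operatorname{rk}_{V_i}\Gamma_i\le\kappa u_i$. For uniform $i$ this has probability at least $c/2$. Call $\Gamma_i$ *absorbed* if $\dim((\Gamma_i\cap\Delta_T)/\Delta_i)>u_i/2$. Suppose that it is both, and put $\Gamma^\circ=\Gamma_i\cap V_i^\perp$. Then $\dim((\Gamma^\circ\cap\Delta_T)/\Delta_i)\ge u_i/4$. For $t\ge i$ we have $\Gamma^\circ\cap\Delta_{t+1}\subseteq E_t$. Therefore
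$$\sum_{t\ge i}\big(\dim(\Gamma_i\cap E_t)-\dim(\Gamma_i\cap\Delta_t)\big)\ge u_i/4.$$
Together with (15) this gives
$$\frac14\sum_i\mathbb P(\Gamma_i\text{ is active and absorbed})\le\sum_t\big(F_t(E_t)-F_t(\Delta_t)\big)\le2e\le6\delta n.$$
Since $24\delta n/T\le c/4$, the subspace $\Gamma_i$ is active and not absorbed with probability at least $c/4$. So for $V=V_T$, with probability at least $c/8$ we have $\Gamma\ne0$ and $\operatorname{rk}_V\Gamma\le2\kappa\dim\Gamma$.

*Step 4: conclusion.* We have covered $S\cap(w+H_T)$ by at most $2^{3\delta n+\sqrt n}\le2^{\delta'n}$ flats whose directions satisfy the hypothesis of Lemma 5.1. Let $E\le\hat H_T$ be given by that lemma. All but a fraction $2^{-\delta'n}$ of the cosets of $E^\perp$ in $w+H_T$ miss these flats, and so are contained in $A+B$. Their codimension in $G$ is at most $\varepsilon n/4+T+\varepsilon'n\le\varepsilon n$.

This holds for every good coset. So for large $n$, all but $5\varepsilon2^n$ of the points with $f*g\ge2\varepsilon$ lie in such a flat. Replacing $\varepsilon$ by $\varepsilon/5$ proves Theorem 3, and with it Theorem 2. ∎
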